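\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\F}{\mathcal F}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SLE}{\mathrm{SLE}}

\title[Negative intersection exponents]{Planar Brownian intersection exponents of negative order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{LSWa}, Lawler, Schramm and Werner completed the computation of the exponents $\xi(k,\lambda)$, which govern the moments of order $\lambda\ge0$ of the probability that a planar Brownian path avoids $k$ others. Their formula remains real down to $\lambda=-1/24$, and Duplantier's multifractal predictions rely on this whole range.

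For any number $k$ of paths with common endpoints, we prove that the moment of order $\lambda<0$ is finite if and only if $\lambda\ge-1/24$. When it is finite, the predicted power law holds up to multiplicative constants, including at the threshold. This gives the decreasing branch of Duplantier's annealed spectrum for the Brownian frontier.

The proof represents the Brownian hull as a core surrounded by a one-sided restriction curve. Averaging over that curve turns a negative moment into a non-negative one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Intersection exponents}
Fix an integer $k\ge1$. Take $k$ independent planar Brownian motions started from $0$ and conditioned to leave the unit disc $\D$ at the point $1$. Let $K^B$ be the union of their traces up to the exit times. For $z\in\D\setminus\{0\}$, let $Z(z)$ be the conditional probability, given $K^B$, that a further Brownian motion started from $z$ reaches $\partial\D$ without touching $K^B$.

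The \emph{intersection exponents} describe the decay of the moments
\[
m_\lambda(z):=\E\big[Z(z)^\lambda;\,Z(z)>0\big]
\]
as $z\to0$. For $\lambda\ge0$ they do not depend on how the paths end, and they are given by the formula of Lawler, Schramm and Werner \cite{LSW2,LSW3,LSWa}
\begin{equation}\label{eq:xi}
\xi(k,\lambda)=\frac{\big(\sqrt{24k+1}+\sqrt{24\lambda+1}-2\big)^2-4}{48}.
\end{equation}
Estimates up to constants are proved in \cite{LSWs}. The value $\xi(2,0)=2/3$ is the reason why the Brownian frontier has dimension $4/3$.

\subsection{Negative moments}
Positive moments are dominated by configurations in which $z$ is unusually exposed. Negative moments are dominated by those in which $z$ lies at the bottom of a long and narrow fjord. Duplantier \cite{Dup} obtained \eqref{eq:xi} from quantum gravity arguments and derived a multifractal spectrum from it by a Legendre transform. The decreasing branch of his spectrum corresponds to $\lambda\in(-1/24,0)$. The prediction is therefore that \eqref{eq:xi} holds all the way to its branch point.

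The existing proofs do not reach this range. The comparison with $\SLE_6$ gives \eqref{eq:xi} for $\lambda\ge1$, and the analyticity theorem of \cite{LSWa} concerns $(0,\infty)$. Both use that $Z^\lambda$ decreases when obstacles are added. For $\lambda<0$, the variable $Z^\lambda1_{Z>0}$ grows as a fjord narrows and drops to zero when it closes. The usual submultiplicativity is lost, and it is not even clear that $m_\lambda(z)$ is finite.

We now describe the closest earlier work. Lawler \cite{Law97} related the spectrum of the frontier to $\xi(2,\cdot)$. The cascade relations, by which exponents of nested packets of paths compose, are due to Lawler and Werner \cite{LW}. Werner \cite{Wer04} explained them in the half-plane through Girsanov transformations of $\SLE_\kappa(\rho)$, and we use this point of view throughout. Conformal restriction was introduced in \cite{LSWr}. Its radial version was constructed by Wu \cite{Wu}, from whom we take the use of loops around the origin, and in a different way by Qian \cite{Qian}. For SLE itself, moments of the derivative of the uniformising map are computed in \cite{BS}, and the almost sure spectrum in \cite{GMS}. Exact formulae for Brownian paths in an annulus were recently found in \cite{CFSX}. To our knowledge, neither the range of finiteness of $m_\lambda$ nor its decay for $\lambda<0$ was known.

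\subsection{Main results}
We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

\begin{theorem}\label{thm:main}
Let $k\ge1$.
\begin{enumerate}
\item \emph{Finite regime.} If $-1/24\le\lambda\le0$, then $m_\lambda$ is bounded on $\D\setminus\{0\}$, and
\[
m_\lambda(z)\asymp|z|^{\xi(k,\lambda)}\qquad\text{as }z\to0,\text{ uniformly in }\arg z.
\]
\item \emph{Divergent regime.} If $\lambda<-1/24$, then $m_\lambda(z)=\infty$ for every $z\in\D\setminus\{0\}$.
\end{enumerate}
\end{theorem}

The threshold does not depend on $k$, and there is no logarithmic correction at the threshold. For instance, $m_{-1/24}(z)$ is of order $|z|^{5/48}$ for one path and $|z|^{7/16}$ for two paths. The proof does not use the known values of the exponents, so the case $\lambda=0$ recovers the disconnection exponents.

\begin{remark}
For $k=1$, rotation invariance shows that the theorem also holds for an unconditioned Brownian motion stopped on $\partial\D$. For $k\ge2$ our proof uses the common exit point, and we make no claim about paths with independent exit points.
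\end{remark}

The main step is a statement about $\SLE_{8/3}(\rho)$. Put $\Delta(x):=x(3x+4)/32$. This function maps $[-2/3,0]$ bijectively onto $[-1/24,0]$.

\begin{theorem}\label{thm:layer}
Let $\rho\ge-5/3$ and let $\eta$ be an $\SLE_{8/3}(\rho)$ in $\HH$ from $0$ to $\infty$, with force point $0^-$. For $z\in\HH$, let $h$ be the probability that a Brownian motion from $z$ exits $\HH\setminus\eta$ through $(0,\infty)$. Let $\theta:=1-\frac1\pi\arg z$.
\begin{enumerate}
\item If $\sigma\in[-2/3,0]$, then $\E[h^{\Delta(\sigma)};h>0]\asymp\theta^{\Delta(\sigma+2\rho+4)}$, uniformly in $z\in\HH$.
\item If $\lambda<-1/24$, then $\E[h^\lambda;h>0]=\infty$ for every $z\in\HH$.
\end{enumerate}
\end{theorem}

\subsection{Link with the multifractal spectrum}
Set $y:=\sqrt{24k+1}-2$.

\begin{corollary}
For every $\alpha>(y+1)/2$, as $z\to0$,
\[
\PP\big(0<Z(z)\le|z|^\alpha\big)=|z|^{I_k(\alpha)+o(1)},\qquad I_k(\alpha):=\frac{y^2\alpha}{24(2\alpha-1)}+\frac{\alpha-2}{24}.
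\]
\end{corollary}

Indeed, $\xi(k,\cdot)$ is smooth and strictly concave on $(-1/24,0)$. Its derivative equals $\alpha$ when $\sqrt{24\lambda+1}=y/(2\alpha-1)$, and at that point $\xi(k,\lambda)-\lambda\alpha=I_k(\alpha)$. Markov's inequality gives the upper bound. The usual tilting argument of the G\"artner--Ellis theorem gives the lower bound.

For $k=2$ and $\alpha>3$ we obtain
\[
2-I_2(\alpha)=\frac{25}{48}\Big(3-\frac1{2\alpha-1}\Big)-\frac\alpha{24}.
\]
This is the spectrum predicted for the Brownian frontier in \cite[(20)]{Dup}, on the whole of its decreasing branch.

\subsection{Outline}
Section \ref{sec:back} collects the facts we need about SLE and explains the main idea. Theorem \ref{thm:layer} is proved in Section \ref{sec:layer} and Theorem \ref{thm:main} in Section \ref{sec:core}. Three elementary estimates are placed in the appendix.

\section{Background}\label{sec:back}

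\subsection{Parameters}
Throughout, $\kappa=8/3$ and we omit it from the notation for SLE. Constants $c,C>0$ may depend on all fixed parameters, but not on $z$. We use
\begin{equation}\label{eq:Delta}
\Delta(x+x')=\Delta(x)+\Delta(x')+\frac{xx'}{2\kappa},\qquad \Delta(-\tfrac43-x)=\Delta(x),\qquad \chi(x):=\frac{3(x+2)^2}{64}-\frac1{12}.
\end{equation}
Note that $\chi(0)=5/48$ and $\chi(-10/3)=0$. For $x\ge-2/3$ we have $\sqrt{24\Delta(x)+1}=1+3x/2$. Hence, if $\lambda=\Delta(\sigma)$ with $\sigma\in[-2/3,0]$,
\begin{equation}\label{eq:ell}
\ell:=\frac{\sqrt{24k+1}-4}{3}\ge\frac13\quad\text{satisfies}\quad k=\Delta(2+2\ell),\qquad \xi(k,\lambda)=\chi(\sigma+2\ell).
\end{equation}

\subsection{SLE with force points}\label{sub:sle}
For a chordal Loewner chain $\partial_tg_t=2/(g_t-W_t)$ we record positions relative to the tip. Thus $z_t=g_t(z)-W_t$, and $V_j=g_t(v_j)-W_t$ for boundary points $v_j$. We often omit the time index. To weights $\rho_j$ at the points $v_j$ we attach the product
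\begin{equation}\label{eq:chordal}
\prod_jg_t'(v_j)^{\Delta(\rho_j)}|V_j|^{\rho_j/\kappa}\prod_{i<j}|V_i-V_j|^{\rho_i\rho_j/2\kappa}.
\end{equation}
A further weight $x$ at an interior point $z$ multiplies this by
\begin{equation}\label{eq:bulk}
(\im z_t)^{\Delta(x)}\,e^{\frac3{64}x(x+\frac83)r_t}\,|z_t|^{x/\kappa}\prod_j|z_t-V_j|^{x\rho_j/2\kappa}.
\end{equation}
Here $r_t$ is the \emph{radial time}: the conformal radius seen from $z$ has been multiplied by $e^{-r_t}$.

For a radial chain, $W$ and $V_j$ denote the arguments of the images of the tip and of the marked points. We write $V_j'$ for the derivative of $V_j$ with respect to its initial value, and $s_{UV}:=|\sin\frac{U-V}2|$. Radial $\SLE(\underline\rho)$ is described by
\begin{equation}\label{eq:sde}
dV_j=\cot\frac{V_j-W}2\,dt,\qquad d\Big(W+\sum_j\frac{\rho_j}2V_j\Big)=\sqrt\kappa\,dB,
\end{equation}
where $B$ is a standard Brownian motion. The associated product is
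\begin{equation}\label{eq:radial}
e^{(\chi(\sum\rho_j)-5/48)t}\prod_j(V_j')^{\Delta(\rho_j)}s_{WV_j}^{\rho_j/\kappa}\prod_{i<j}s_{V_iV_j}^{\rho_i\rho_j/2\kappa}.
\end{equation}

We need two results of Schramm and Wilson \cite{SW}.
\begin{itemize}
\item \emph{Change of target.} A chordal process, viewed towards an interior point or another boundary point, is a time change of the process with the same boundary weights and one more weight at the old target. This weight makes the total, including any weight at the new target, equal to $\kappa-6=-10/3$. This holds until the two targets are separated.
\item \emph{Change of weights.} Suppose that two systems of weights agree at the force points that can touch the tip. The ratio $M$ of their products is a positive local martingale for the first process, and weighting by $M$ gives the second.
\end{itemize}
We use the latter in the form $\E[M_\tau F;\tau<\zeta]=M_0\E^*[F;\tau<\zeta]$, for a stopping time $\tau$ and an $\F_\tau$-measurable $F\ge0$. Here $\E^*$ refers to the second process, and $\zeta$ is the first time a factor of $M$ degenerates. This identity does not require $M$ to be a true martingale.

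We also use the following standard facts from \cite{MS}; see also \cite[Section 2]{MW}. We write $\SLE(\rho;b)$ for the process with weights $\rho$ at $0^-$ and $b$ at $0^+$.
\begin{enumerate}
\item[(S1)] If the partial sums of the weights on each side exceed $-2$, chordal $\SLE(\underline\rho)$ is a continuous transient curve. If those on the right are at least $-2/3$, it does not touch $(0,\infty)$, and it avoids any given hull attached to $(0,\infty)$ with positive probability.
\item[(S2)] Its law depends continuously on the positions of the force points, also when they tend to $0^\pm$. By scaling, the configuration at time $t$ divided by $\sqrt t$ converges in law as $t\to\infty$. In the limit, the images of the two extremities of the hull are a.s.\ distinct from the tip. The radius of the hull divided by $\sqrt t$ is tight.
\item[(S3)] Let $\rho_1,\rho_2>-2$ and $b\ge0$. Let $\eta'$ be an $\SLE(\rho_1;\rho_2+2+b)$. Given $\eta'$, let $\eta$ be an $\SLE(\rho_2;b)$ in the domain to its right. Then $\eta$ is an $\SLE(\rho_1+\rho_2+2;b)$.
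\end{enumerate}

\subsection{Conformal restriction}
Let $A$ be a bounded hull in $\HH$ attached to $(0,\infty)$. Let $\Phi_A:\HH\setminus A\to\HH$ be conformal, with $\Phi_A(0)=0$ and $\Phi_A(z)\sim z$ at infinity. For $\SLE(\rho)$ with $\rho>-2$ and force point $O\le0$, \cite[Section 8.3]{LSWr} gives
\begin{equation}\label{eq:avoid}
\PP(\eta\cap A=\emptyset)=\Phi_A'(0)^{5/8}\,\Phi_A'(O)^{\Delta(\rho)}\,\big(\Phi_A(O)/O\big)^{\rho/\kappa}.
\end{equation}
For fixed $A$ this is bounded below uniformly in $O$. For $O=0^-$ it equals $\Phi_A'(0)^{\Delta(\rho+2)}$, and $\Phi_A'(0)$ is the ratio of the boundary Poisson kernels between $0$ and $\infty$ in $\HH\setminus A$ and in $\HH$.

In the disc, let $\mathcal A$ be the family of hulls $A$ attached to $\partial\D$ with $0,1\notin A$. Now $\Phi_A:\D\setminus A\to\D$ is normalised to fix $0$ and $1$. We use the following facts \cite{Law05,Wu,Wer08}.
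\begin{enumerate}
\item[(R1)] $\PP(K^B\cap A=\emptyset)=|\Phi_A'(1)|^k$. For a random continuum $K\ni0$ with $K\cap\partial\D=\{1\}$, the avoidance probabilities determine the law of the component of $\D\setminus K$ adjacent to $\partial\D$.
\item[(R2)] Radial SLE from $1$ to $0$ avoids $A$ with probability $|\Phi_A'(1)|^{5/8}|\Phi_A'(0)|^{5/48}$. Conditionally on this event, its image under $\Phi_A$ is again a radial SLE.
\item[(R3)] Let $\mathfrak m$ be the Brownian loop measure on loops in $\D$ that surround $0$. It can be normalised so that the loops leaving a simply connected subdomain have mass $\log(1/R)$, where $R$ is the conformal radius of that subdomain at $0$.
\end{enumerate}
We also have
\begin{equation}\label{eq:loops}
\mathfrak m\big(\text{loops surrounding the disc }r\D\big)\ge\log(1/r)-C.
\end{equation}
Indeed, by the standard disconnection estimate, the loops of diameter about $2^nr$ whose outer boundary meets $r\D$ have mass $O(2^{-cn})$.

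\subsection{Main idea}
The value $1/24$ can be seen on a single boundary point $x>0$ of a chordal SLE. Let $X=g_t(x)-W_t$ and use the clock $du=dt/X^2$. Then $\log X$ is a Brownian motion with variance $8/3$ and drift $2/3$, while $g_t'(x)=e^{-2u}$. A fjord is created by keeping $X$ small for a long time $u$. By the Cameron--Martin theorem, cancelling the drift costs $e^{-u/12}$, and the moment of order $\lambda<0$ gains $e^{2|\lambda|u}$. The two balance at $\lambda=-1/24$. The same comparison of cost and gain governs negative moments of exponential functionals of Brownian motion; see for instance \cite[Section 2.4]{BW}.

For Brownian paths we cannot follow the walls of a fjord in this way. Instead we show that the frontier of $K^B$ can be produced in two steps. We first sample a core $K_0$, and then an $\SLE(\ell-2)$ going around it. By Theorem \ref{thm:layer}, averaging over the second step replaces the order $\Delta(\sigma)$ by $\Delta(\sigma+2\ell)$. Since $\sigma\ge-2/3$ and $\ell\ge1/3$, the new order is non-negative. The remaining problem is monotone and can be solved directly.

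\section{Proof of Theorem \ref{thm:layer}}\label{sec:layer}

Let $O\le0\le P$ be the images of the leftmost and rightmost points of the hull at time $t$, relative to the tip. Set
\[
I_t:=\tfrac1\pi\arg z_t,\qquad h_t:=1-\tfrac1\pi\arg(z_t-P).
\]
Then $h_t$ is decreasing and $h_0=\theta$. On $\{h>0\}$ we have $h_t\to h$ and $I_t\to0$.

We also view the curve as a radial chain towards $z$. We use the same letters for the marked points, and $T$ for the image of $\infty$. The counterclockwise order is $O,W,P,T$. The arcs $(T,W)$ and $(P,T)$ have lengths $2\pi I$ and $2\pi h_t$. The two pictures are related by
\begin{equation}\label{eq:dictionary}
\frac{|z_t|}{P}=\frac{s_{PT}}{s_{WP}},\qquad\frac{|z_t-O|}{P-O}=\frac{s_{PT}}{s_{OP}}.
\end{equation}

\subsection{Upper bound for a thin layer}

\begin{lemma}\label{lem:thin}
Let $\rho\in[-5/3,0]$, $\sigma\in[-2/3,0]$ and $b\in\{0\}\cup[1/3,\infty)$. Put $\Sigma:=\sigma+2b$ and $\mu:=\Delta(\Sigma)$. If $\eta$ is an $\SLE(\rho;b)$, then
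\[
\E[h^\mu;h>0]\le C\theta^{\Delta(\Sigma+2\rho+4)}.
\]
\end{lemma}

\begin{proof}
Write $\lambda=\Delta(\sigma)$ and fix a small $\varepsilon>0$. Let $\tau_1$ be the first time at which $I\le\varepsilon$ and $h_t\le\varepsilon$. Let $\tau_j'$ be the first time after $\tau_j$ at which $I=2\varepsilon$, and $\tau_{j+1}$ the first time after $\tau_j'$ at which $I=\varepsilon$. These times are infinite if they do not occur before $z$ is separated from $\infty$. The event $\{0<h<\varepsilon\}$ is covered by the events
\[
E_j:=\{\tau_j<\infty,\ \tau_j'=\infty,\ h>0\}.
\]
The event $\{h\ge\varepsilon\}$ requires $\theta\ge\varepsilon$ and contributes $O(1)$, so we may ignore it.

\medskip\noindent\emph{Step 1: the last passage.} We claim that
\begin{equation}\label{eq:return}
\E[h^\mu;E_j\mid\F_{\tau_j}]\le C\,h_{\tau_j}^{\mu+\Sigma(\rho+2)/2\kappa}\,s_{OP}(\tau_j)^{-\sigma\rho/2\kappa}.
\end{equation}
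On $[\tau_j,\tau_j')$ we have $I\le2\varepsilon$ and $h_t\le\varepsilon$. So $z_t$ lies in the half-disc with diameter $[0,P]$, that is, $|z_t|^2\le P\re z_t$. With $d:=|z_t-P|$, this gives
\begin{equation}\label{eq:geom}
h_t\asymp\frac{\im z_t}d,\qquad\frac{|z_t|}{\sqrt2P}\le\frac{|z_t-O|}{P-O}\le1,\qquad\partial_t\log d=-\frac{2\re z_t}{P|z_t|^2}\le-\frac2{P^2}.
\end{equation}
At time $\tau_j$ one of $I$ and $h_t$ equals $\varepsilon$. Hence $s_{WP}\asymp1$, and $|z_t|/P\asymp h_{\tau_j}$ by \eqref{eq:dictionary}. In the rest of this step we restart the chain at $\tau_j$.

\emph{Case $b=0$.} Here $\Sigma=\sigma$. Add the weights $\sigma$ at $z$ and $-\sigma$ at $P$. By \eqref{eq:chordal} and \eqref{eq:bulk}, the corresponding local martingale is
\[
M=\Big(\frac{\im z_t}d\Big)^{\lambda}\Big(\frac{G}{d}\Big)^{\Delta(-\sigma)}e^{\frac3{64}\sigma(\sigma+\frac83)r_t}\,\varphi,\qquad
\varphi:=\Big(\frac{|z_t|}P\Big)^{\sigma/\kappa}\Big(\frac{|z_t-O|}{P-O}\Big)^{\sigma\rho/2\kappa},
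\]
where $G$ is the derivative of the flow at $P$. Since $\partial_t\log G=-2/P^2$, the ratio $G/d$ is increasing by \eqref{eq:geom}, and $\Delta(-\sigma)\ge0$. The exponential factor is at least $e^{-r_t/16}$. Finally, \eqref{eq:geom} gives $\varphi\ge c(|z_t|/P)^{\sigma(\rho+2)/2\kappa}\ge c$. Therefore
\[
\E[h_t^\lambda;t<\tau_j']\le C\,h_{\tau_j}^\lambda\,\varphi(\tau_j)\,\E^*\big[e^{r_t/16};t<\tau_j'\big].
\]
By \eqref{eq:dictionary}, $h_{\tau_j}^\lambda\varphi(\tau_j)$ is comparable to the right side of \eqref{eq:return}. By Fatou's lemma, it remains to bound the last expectation uniformly in $t$.

In the radial picture, the weighted process has weights $\rho$, $-\sigma$ and $-10/3-\rho$ at $O$, $P$ and $T$. Before $\tau_j'$, these points and $W$ lie on an arc of length $6\pi\varepsilon$, and $T$ decreases at speed at least $\cot2\pi\varepsilon$. The coefficients in the second equation of \eqref{eq:sde} sum to $-2/3-\sigma/2\le-1/3$. Surviving up to radial time $r$ thus forces
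\[
\sqrt\kappa B_r\ge\tfrac13r\cot(2\pi\varepsilon)-C.
\]
For $\varepsilon$ small this has probability at most $Ce^{-r}$, which proves \eqref{eq:return}.

\emph{Case $b\ge1/3$.} Now $\Sigma\ge0$, and \eqref{eq:return} is trivial if $\Sigma=0$. Assume $\Sigma>0$, rescale so that $d=1$ at $\tau_j$, and put $w:=\re z_t/P$. If $w\ge1/2$ at $\tau_j$, then $h_{\tau_j}\asymp1$ and there is nothing to prove.

Otherwise, use the clock $v:=-\log d$, and let $S$ be the first time at which $w=1/2$, $v=1$ or $I=2\varepsilon$. Before $S$ we have $P\le2$, so $S$ is finite by \eqref{eq:geom}. Let $m\ge1$ be the value of $P-O$ at $\tau_j$. We have
\[
\partial_v\log(P-O)=\frac{|z_t|^2}{|O|\re z_t}\le\frac P{|O|},
\]
which is at most $1$ when $P-O\ge4$. Hence $P-O\le Cm$ before $S$.

Add the weight $\Sigma$ at $z$. The exponential factor in \eqref{eq:bulk} is increasing, so
\[
L:=F\,|z_t|^{\Sigma/\kappa}|z_t-O|^{\Sigma\rho/2\kappa}d^{\Sigma b/2\kappa},\qquad F:=(\im z_t)^\mu,
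\]
is a positive supermartingale. By \eqref{eq:geom},
\[
L_{\tau_j}\le C\,h_{\tau_j}^{\mu+\Sigma(\rho+2)/2\kappa}m^{\Sigma\rho/2\kappa},\qquad L\ge c\,Fw^{\Sigma/\kappa}m^{\Sigma\rho/2\kappa}\quad\text{up to time }S.
\]
On $E_j$ we have $h^\mu\le CF_S$, and either $w_S=1/2$ or $v_S=1$. Since $\partial_vF=-\mu F/w$, Lemma \ref{lem:jensen} gives in both cases
\[
h^\mu\le C\big(Fw^{\Sigma/\kappa}\big)_S+C\int_0^1Fw^{\Sigma/\kappa}1_{v\le v_S}\,dv.
\]
Optional stopping now yields \eqref{eq:return}, because the power of $s_{OP}$ there is at least $1$.

\medskip\noindent\emph{Step 2: the approach.} From now on we use radial time. If $I_{\tau_1}<\varepsilon$, then $h_{\tau_1}=\varepsilon\le\theta$ and the right side of \eqref{eq:return} is $O(1)$. So we only need to consider times $\tau_j$ at which $I=\varepsilon$.

Let $Y$ start from a point in the middle half of the arc $(P,T)$, and write $\langle\cdot\rangle$ for the average over this starting point. We have $h_t\ge\frac\theta2\langle Y_t'\rangle$, so by Jensen's inequality
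\begin{equation}\label{eq:avg}
h_t^\lambda\le C\theta^\lambda\langle(Y_t')^\lambda\rangle.
\end{equation}
Change the weights at $(O,P,Y,T)$ from $(\rho,b,0,-10/3-\rho-b)$ to $(\rho,b,\sigma,\rho+b+2)$. The two weights at $T$ have the same image under $\Delta$, and their difference is $q:=2\rho+2b+16/3$. By \eqref{eq:radial}, the local martingale is
\[
M=e^{\chi(\Sigma+2\rho+2)t}(Y')^\lambda\Big(s_{WY}\,s_{OY}^{\rho/2}s_{PY}^{b/2}s_{YT}^{(\rho+b+2)/2}\Big)^{\sigma/\kappa}\Big(s_{WT}\,s_{OT}^{\rho/2}s_{PT}^{b/2}\Big)^{q/\kappa}.
\]
At time $0$ we have $O=W=P$, $s_{WY}\asymp s_{YT}\asymp\theta$ and $s_{WT}\le\pi\theta$. With \eqref{eq:Delta}, this gives
\begin{equation}\label{eq:M0}
\theta^\lambda M_0\le C\theta^{\Delta(\Sigma+2\rho+4)}.
\end{equation}
At time $\tau_j$, the points $P,Y,T,O,W$ lie in this order on a short arc, and $s_{WT}\asymp1$. In particular $s_{PY},s_{YT}\le s_{PT}\asymp h_{\tau_j}$ and $s_{OY},s_{OP}\ge s_{OT}$. Collecting exponents with \eqref{eq:Delta},
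\[
M_{\tau_j}\ge c\,e^{\chi(\Sigma+2\rho+2)\tau_j}\,(Y')^\lambda\,h_{\tau_j}^{\mu-\lambda+\Sigma(\rho+2)/2\kappa}\,s_{OT}^{\rho(q+\sigma)/2\kappa}.
\]
By \eqref{eq:avg}, the right side of \eqref{eq:return} is therefore at most
\[
C\theta^\lambda\langle M_{\tau_j}\rangle\,e^{-\chi(\Sigma+2\rho+2)\tau_j}\,s_{OT}^{|\rho|(q+2\sigma)/2\kappa}.
\]
The number $\chi(\Sigma+2\rho+2)$ may be negative, but Lemma \ref{lem:arc} gives $s_{OT}\le2e^{-\tau_j/2}$. Put $n:=\rho+2\in[1/3,2]$. Then $\Sigma+2\rho+4\ge2n-2/3\ge0$ and $q+2\sigma\ge2n$, so
\[
\chi(\Sigma+2\rho+2)+\frac{|\rho|(q+2\sigma)}{4\kappa}\ge\frac3{16}\Big(n-\frac13\Big)^2-\frac1{12}+\frac3{16}n(2-n)=\frac n4-\frac1{16}\ge\frac1{48}.
\]
Together with \eqref{eq:M0}, this shows that the remaining contribution to $\E[h^\mu;h>0]$ is at most
\begin{equation}\label{eq:sum}
C\theta^{\Delta(\Sigma+2\rho+4)}\Big\langle\sum_j\E^*\big[e^{-\tau_j/48};\tau_j<\zeta\big]\Big\rangle.
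\end{equation}

\medskip\noindent\emph{Step 3: summing over the passages.} Restart the weighted process at $\tau_j'$, and let $\omega_t:=\sup_{s\le t}|W_s-W_0|$. While $I\in[\varepsilon,3\varepsilon]$, the points $P,Y,T$ move at bounded speed. The point $O$ decreases, and its speed is at most $2/(W-O)$, so $O_0-O_t\le\omega_t+2\sqrt t$. Since $|\rho|/2\le5/6$, equation \eqref{eq:sde} gives
\[
\omega_t\le\sqrt\kappa\sup_{s\le t}|B_s|+\tfrac56(\omega_t+2\sqrt t)+Ct.
\]
Hence there is $c>0$ such that, with conditional probability at least $1/2$, the time $\tau_{j+1}$ does not occur before $\tau_j'+c$. The series in \eqref{eq:sum} is thus dominated by a fixed geometric series.
\end{proof}

\subsection{Upper bound in general}
Write $\rho+2=n_1+\dots+n_p$ with $n_i\in[1/3,2]$, and put $b_i:=n_1+\dots+n_{i-1}$. By (S3) we can sample curves $\eta_p,\dots,\eta_1=\eta$ from left to right, where $\eta_i$ is an $\SLE(n_i-2;b_i)$ in the domain to the right of $\eta_{i+1}$, and $\eta_{p+1}$ is the negative half-line. Let $h^{(i)}$ be the analogue of $h$ for $\eta_i$, so that $h^{(p+1)}=\theta$. Lemma \ref{lem:thin} and conformal invariance give
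\[
\E\big[(h^{(i)})^{\Delta(\sigma+2b_i)};h^{(i)}>0\mid\eta_{i+1},\dots,\eta_p\big]\le C(h^{(i+1)})^{\Delta(\sigma+2b_{i+1})}1_{h^{(i+1)}>0}.
\]
Iterating proves the upper bound in Theorem \ref{thm:layer}(1).

\subsection{Lower bound}
Write $\lambda=\Delta(\sigma)$ and $n=\rho+2$. Since $h^\lambda\ge1$ on $\{h>0\}$, formula \eqref{eq:avoid} gives the bound when $\theta$ is bounded away from $0$. Assume that $\theta$ is small.

\medskip\noindent\emph{Step 1: reaching the scale of $z$.} Apply a M\"obius map so that the curve goes from $0$ to $2$ and $z=iR$, with $R\asymp1/\theta$. View it as a chordal chain towards $\infty$. Let $Y$ and $T$ be the images of $1$ and $2$. Change the weights at $(O,Y,T)$ from $(\rho,0,-10/3-\rho)$ to $(\rho,\sigma,n)$. With $q=2n+4/3$, the local martingale is
\[
M=g_t'(1)^\lambda\big(Y(Y-O)^{\rho/2}(T-Y)^{n/2}\big)^{\sigma/\kappa}\big(T(T-O)^{\rho/2}\big)^{q/\kappa}.
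\]
The weighted law does not depend on $R$. By (S1), the weighted curve is transient and does not touch $(0,\infty)$. So the ratios of $g_t'(1)$, $T-Y$ and $T-P$ converge a.s.\ to positive finite limits.

Take $t=\delta R^2$ with $\delta$ small and fixed. By (S2), with weighted probability at least $1/2$,
\begin{itemize}
\item the hull is contained in $\frac R2\D$;
\item $|O|$, $P$ and $T$ are all of order $R$;
\item $g_t'(1)\asymp T-Y\asymp T-P$.
\end{itemize}
Call this event $G$. On $G$ we have $h_t\asymp(T-P)/R$ and $M_t\asymp(Rh_t)^{\lambda+\sigma n/2\kappa}R^{(\sigma+q)n/2\kappa}$. Since $M_0\asymp1$, \eqref{eq:Delta} gives
\begin{equation}\label{eq:low1}
\E\big[h_t^{\lambda+\sigma n/2\kappa};G\big]\ge cR^{-\Delta(\sigma+2n)}.
\end{equation}

\medskip\noindent\emph{Step 2: leaving it.} On $G$, map the remaining domain onto $\HH$ so that $(O,W,T)$ goes to $(-1,0,\infty)$. Then $z$ lands in a fixed compact subset of $\HH$, and $P$ lands at a point $p\asymp1/h_t$, which is large. Restart the chain there, and add the weight $\sigma$ at the point $1$. Writing $X$ for the image of $1$, the local martingale is
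\[
g_s'(1)^\lambda X^{\sigma/\kappa}(X-O)^{\sigma\rho/2\kappa}.
\]
The weighted law does not depend on the configuration.

Fix a hull $A$ attached to $(0,\infty)$ whose interior is connected and contains the compact set and a half-disc around $1$. Take $s=\delta'p^2$ with $\delta'$ small. By (S1) and (S2), with weighted probability at least $c$, the curve up to time $s$ avoids $A$ and stays in $\frac p2\D$, and $X\asymp X-O\asymp p$. On this event $G'$, Koebe's theorem gives $|z_s-X|\le Cg_s'(1)\le C$, and so $h_s\le Cg_s'(1)/p$. By \eqref{eq:avoid}, applied to the half-disc of radius $X/2$ around $X$, the conditional probability of $\{h>0\}$ is then at least $c$.

As $h^\lambda\ge h_s^\lambda$ on $\{h>0\}$, we obtain on $G$
\[
\E[h^\lambda;h>0\mid\F_t]\ge cp^{-\lambda}\,\E[g_s'(1)^\lambda;G']\ge cp^{-\lambda-\sigma n/2\kappa}.
\]
Combined with \eqref{eq:low1}, this completes the proof of Theorem \ref{thm:layer}(1).

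\subsection{Divergence}
Fix $z$ and $\lambda<-1/24$, and write $X:=\re z_t$. For any $\delta>0$, the process reaches with positive probability a state in which
\[
X>0,\qquad\im z_t\le\delta X,\qquad X\le\delta\min(P,|O|).
\]
Indeed, once $O\ne W$, its law is locally equivalent to that of radial SLE towards $z$. So with positive probability $I$ takes a prescribed small value at an arbitrarily large radial time. At that time $s_{PT}$ and $s_{OT}$ are as small as we wish, by Lemma \ref{lem:arc}.

Restart from such a state and use the clock $du=dt/X^2$. For a Brownian motion $\beta$,
\[
d\log X=\sqrt\kappa\,d\beta+\Big(\frac{2X^2}{|z_t|^2}-\frac43-\frac{\rho X}{|O|}\Big)du.
\]
Moreover $X-O$ is increasing, and
\[
\partial_u\log\im z_t=-\frac{2X^2}{|z_t|^2},\qquad\partial_u\log(P-X)\ge-\frac{2X}P.
\]
Let $G_u$ be the event that $|\log(X_s/X_0)+\varepsilon s|\le1/\varepsilon$ for all clock times $s\le u$. If $\delta$ is small in terms of $\varepsilon$, the relations above show that on $G_u$ the ratios $\im z_t/X$ and $X/|O|$ stay below $\varepsilon$, and that $P-X$ stays above half of its initial value. The drift of $\log X$ is then $2/3+O(\varepsilon)$.

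Change the measure so that this drift becomes $-\varepsilon$. The event $G_u$ then has probability at least $ce^{-C\varepsilon^2u}$. On $G_u$, the density of the old measure with respect to the new one is at least $ce^{-u(1/12+O(\sqrt\varepsilon))}$, except on an event of probability $e^{-cu/\varepsilon}$. Hence, for large $u$,
\[
\PP(G_u)\ge c\,e^{-u(1/12+O(\sqrt\varepsilon))}.
\]
On $G_u$ we have $h\le Ce^{-(2-O(\varepsilon))u}$, and $h>0$ with conditional probability at least $c$ by \eqref{eq:avoid}. Since $2|\lambda|>1/12$, we can fix $\varepsilon$ small and let $u\to\infty$. This proves Theorem \ref{thm:layer}(2).\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:core}

Let $\ell$ be as in \eqref{eq:ell}, and put $a:=\Delta(\ell)$.

\subsection{The core}
Let $\gamma$ be a simple radial Loewner curve in $\D$ from $1$ to $0$, with maps $g_t$. The image of $\partial\D\setminus\{1\}$ at time $t>0$ is an arc $(V_1,V_2)$. Put
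\[
u:=\frac{V_2-V_1}2,\qquad w:=s_{WV_1}s_{WV_2}.
\]
Let $H_t$ be the boundary Poisson kernel of $\D\setminus\gamma[0,t]$ between the prime ends $1^+$ and $1^-$. Only ratios of such kernels are used, and these are well defined. The Loewner equation gives
\begin{equation}\label{eq:uH}
\partial_tu=-\frac{\sin u}{2w},\qquad\partial_t\log H_t=-\frac{\sin^2u}{2w^2}.
\end{equation}

Write $\bP$ for the law of radial SLE. For $x\ge0$, write $\bQ^x$ for the law of radial $\SLE(x,x)$ with force points $1^\pm$. By \eqref{eq:radial}, between any two positive times the density of $\bQ^x$ with respect to $\bP$ is the ratio of the values of
\begin{equation}\label{eq:N}
H_t^{\Delta(x)}N_t^x,\qquad N_t^x:=e^{(\chi(2x)-5/48)t}\,w^{x/\kappa}(\sin u)^{\Delta(2x)}.
\end{equation}

Let $S>0$ be a bounded stopping time. Sample $\gamma[0,S]$ under $\bQ^\ell$ and continue the curve under $\bP$. Independently, sample a Poisson process of loops with intensity $\frac5{48}\mathfrak m$. The \emph{core} $K_0$ is the union of $\gamma$ and the loops. Let $D_0$ be the component of $\D\setminus K_0$ adjacent to $\partial\D$. It is simply connected, and it agrees with $\D\setminus\gamma[0,S]$ near $1^\pm$. Let $\nu$ be the measure obtained by weighting this construction by
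\[
\frac{\Theta_S}{N_S^\ell},\qquad\Theta_S:=\Big(\frac{H_{D_0}}{H_S}\Big)^a\in(0,1],
\]
where $H_{D_0}$ is the Poisson kernel of $D_0$ between $1^+$ and $1^-$. By \eqref{eq:N}, $\nu$ does not depend on $S$.

Let $S_v$ be the time at which $u=v$. It is bounded by Lemma \ref{lem:arc}.

\begin{lemma}\label{lem:finite}
We have $\bQ^\ell[1/N^\ell_{S_{\pi/4}}]<\infty$. In particular, $\nu$ is a finite non-zero measure.
\end{lemma}

\begin{proof}
Put $F_v:=(H_{S_v}/H_{S_{\pi/2}})^a$ for $v\in[\pi/4,\pi/2]$. By \eqref{eq:uH}, $\log F_v$ decreases at rate $a\sin v/w$ as $v$ decreases. Lemma \ref{lem:jensen} gives $F_{\pi/4}\le C\int F_v\,w_{S_v}^{\ell/\kappa}\,dv$. We take the $\bP$-expectation given $\F_{S_{\pi/2}}$, integrate against $\bQ^\ell/N^\ell_{S_{\pi/2}}$, and use \eqref{eq:N} on both sides. This yields
\[
\bQ^\ell\big[1/N^\ell_{S_{\pi/4}}\big]\le C\int_{\pi/4}^{\pi/2}\bQ^\ell\big[w_{S_v}^{\ell/\kappa}/N^\ell_{S_v}\big]\,dv.
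\]
The variable in the last expectation is bounded.
\end{proof}

\subsection{Identification with the Brownian hull}
Sample $K_0$ from $\nu$, normalised to be a probability measure. Given $K_0$, let $\eta$ be an $\SLE(\ell-2)$ in $D_0$ joining the prime ends $1^\pm$. We orient it so that $\partial\D$ is on its right, and put the force point on the side of $K_0$. Set $K:=K_0\cup\eta$.

\begin{proposition}\label{prop:id}
For every $A\in\mathcal A$, we have $\PP(K\cap A=\emptyset)=|\Phi_A'(1)|^k$.
\end{proposition}

\begin{proof}
By \eqref{eq:avoid}, if $K_0$ avoids $A$, then $\eta$ avoids $A$ with conditional probability $\Xi:=(H_{D_0\setminus A}/H_{D_0})^a$.

Let $S$ be the exit time of $\gamma$ from a small disc around $1$ that is far from $A$. We mark with a tilde the quantities attached to $\tilde\gamma:=\Phi_A(\gamma)$. Let $\phi_t:=\tilde g_t\circ\Phi_A\circ g_t^{-1}$, and let $\Lambda_t$ be the ratio of the Poisson kernels between $1^+$ and $1^-$ in $\D\setminus(\gamma[0,t]\cup A)$ and in $\D\setminus\gamma[0,t]$. For $0<t\le S$, define
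\[
R_t:=|\phi_t'(e^{iW_t})|^{5/8}\,\Big|\frac{\phi_t'(0)}{\Phi_A'(0)}\Big|^{5/48}\Lambda_t^a\,\frac{\tilde N_t^\ell}{N_t^\ell}.
\]
Given $\gamma[0,S]$, (R2) and (R3) show that the first two factors of $R_S$ are the probability that the rest of $\gamma$ and the loops avoid $A$. On this event, their images under $\Phi_A$ are again a radial SLE and an independent Poisson process of loops. Moreover $\Theta_S\Xi=\Lambda_S^a\tilde\Theta_S$. Writing $\vartheta_S$ for the conditional expectation of $\Theta_S$ given $\gamma[0,S]$, we obtain
\begin{equation}\label{eq:cov}
\nu[\Xi;K_0\cap A=\emptyset]=\bQ^\ell\big[R_S\,\tilde\vartheta_S/\tilde N_S^\ell\big].
\end{equation}

For $0<s<t\le S$, the ratio $R_t/R_s$ is a product of three densities. The first passes from $\bQ^\ell$ to $\bP$, by \eqref{eq:N}. The second makes $\tilde\gamma$ a radial SLE, by (R2). The third passes from $\bP$ to $\bQ^\ell$ for $\tilde\gamma$, by \eqref{eq:N} again. So $R$ is a $\bQ^\ell$-martingale on $(0,S]$, and under the weighted law $\tilde\gamma$ evolves as radial $\SLE(\ell,\ell)$ after any positive time.

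By reflection and Koebe's theorem, $|\phi_t'|$ is bounded above and below on the short arc that is the image of $\gamma[0,t]$. It converges uniformly there to $|\Phi_A'(1)|$ as $t\to0$. Hence $R$ is bounded, $\Lambda_t\to1$, and by \eqref{eq:Delta} and \eqref{eq:ell},
\[
R_{0^+}=|\Phi_A'(1)|^{5/8+2\ell/\kappa+\Delta(2\ell)}=|\Phi_A'(1)|^{\Delta(2+2\ell)}=|\Phi_A'(1)|^k.
\]
The continuity in (S2) carries over to the radial process by a change of target. It shows that, under the law weighted by $R_S/R_{0^+}$, the curve $\tilde\gamma$ has law $\bQ^\ell$ up to the stopping time that corresponds to $S$. Since $\nu$ does not depend on the stopping time, the right side of \eqref{eq:cov} equals $|\Phi_A'(1)|^k\,\nu[1]$.
\end{proof}

\subsection{Moments of the core}
Let $Z_0(z)$ be the harmonic measure of $\partial\D$ in $D_0$ seen from $z$. We set $Z_0(z)=0$ if $z\notin D_0$.

\begin{proposition}\label{prop:core}
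For $x\in[0,\ell]$, as $z\to0$,
\[
\nu\big[Z_0(z)^{\Delta(2x)};Z_0(z)>0\big]\asymp|z|^{\chi(2x)}.
\]
\end{proposition}

\begin{proof}
Put $\mu:=\Delta(2x)\ge0$, $S:=S_{\pi/4}$ and $t:=\log(1/(8|z|))$. For small $z$ we have $t\ge S+1$. Under $\nu$, the initial segment $\gamma[0,S]$ is sampled from the finite measure $\bQ^\ell/N_S^\ell$ of Lemma \ref{lem:finite}. The rest is sampled as before and weighted by $\Theta_S$. Below, $\bE$ denotes the $\bP$-expectation given $\gamma[0,S]$.

\medskip\noindent\emph{Upper bound.} If $z\in D_0$, no loop surrounds $z$. By \eqref{eq:loops} this has probability at most $C|z|^{5/48}$, independently of $\gamma$. By Koebe's theorem $\gamma[0,t]$ avoids $2|z|\D$, so Harnack's inequality gives $Z_0(z)\le Cu_t$.

Since $0\le\Delta(x)\le a$, we have $\Theta_S\le(H_s/H_S)^{\Delta(x)}$ for all $s\ge S$. By \eqref{eq:uH}, $\partial_s\log\tan(u_s/2)=-1/(2w_s)$. Lemma \ref{lem:jensen} therefore gives
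\[
u_t^\mu\le C\int_{t-1}^tu_s^\mu w_s^{x/\kappa}\,ds,
\]
which is also trivially true for $x=0$. By \eqref{eq:N},
\[
\bE\big[(H_s/H_S)^{\Delta(x)}u_s^\mu w_s^{x/\kappa}\big]\le Ce^{-(\chi(2x)-5/48)s}N_S^x,
\]
and $N^x_S$ is bounded. Multiplying these estimates gives the upper bound.

\medskip\noindent\emph{Lower bound.} Let $G$ be the event that $w_t\ge\delta$ and $H_t/H_S\ge\delta$. By Lemma \ref{lem:tight} we can fix $\delta>0$, and a set of initial segments of positive measure, such that $N_S^x\ge\delta$ and $\bQ^x(G\mid\F_S)\ge1/2$ for all $t$ on this set. There, \eqref{eq:N} gives
\begin{equation}\label{eq:lowcore}
\bE\big[(H_t/H_S)^au_t^\mu;G\big]\ge c\,|z|^{\chi(2x)-5/48}.
\end{equation}

Consider the configuration on $G$ after applying $g_t$. The arc $(V_1,V_2)$ is short and at distance at least $c$ from the tip, and $c\le|g_t(z)|\le1/2$. Choose a hull $A$ that contains a neighbourhood of this arc and of a path joining it to $g_t(z)$, and that stays at distance $c$ from $0$ and from the tip. By compactness, finitely many such hulls cover all configurations.

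By (R2), the image of the rest of $\gamma$ avoids $A$ with probability at least $c$. By (R3), all the loops lie in $c'|z|\D$ with probability $(c'|z|)^{5/48}$. For $c'$ small they then avoid $g_t^{-1}(A)$. When both events occur, $D_0$ contains the interior of $g_t^{-1}(A)$. Hence $Z_0(z)\ge cu_t$ and $\Theta_S\ge c(H_t/H_S)^a$. Together with \eqref{eq:lowcore}, this gives the lower bound.
\end{proof}

\subsection{Conclusion}
By Proposition \ref{prop:id} and (R1), $Z(z)$ has the same law as the harmonic measure of $\partial\D$ in $\D\setminus K$ seen from $z$. Given $K_0$, map $D_0$ onto $\HH$ so that $\eta$ goes from $0$ to $\infty$. This is the setting of Theorem \ref{thm:layer}, with $\rho=\ell-2\ge-5/3$ and $\theta=Z_0(z)$.

If $\lambda=\Delta(\sigma)$ with $\sigma\in[-2/3,0]$, we obtain
\[
m_\lambda(z)\asymp\nu\big[Z_0(z)^{\Delta(\sigma+2\ell)};Z_0(z)>0\big].
\]
The right side is bounded, because $\sigma+2\ell\ge0$. By Proposition \ref{prop:core} with $x=\ell+\sigma/2\in[0,\ell]$, it is of order $|z|^{\chi(\sigma+2\ell)}$. This is $|z|^{\xi(k,\lambda)}$ by \eqref{eq:ell}.

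If $\lambda<-1/24$, the conditional moment given $K_0$ is infinite on $\{z\in D_0\}$. This event has positive probability, by Proposition \ref{prop:id} applied to a hull containing $z$ in its interior.\qed

\begin{remark}
For $k=1$ and $\lambda=-1/24$ we have $\sigma+2\ell=0$, so only the loops contribute to the decay. This explains why $\xi(1,-1/24)$ equals $5/48$, the interior restriction exponent of radial $\SLE_{8/3}$.
\end{remark}

\appendix
\section{Three elementary estimates}

\begin{lemma}\label{lem:arc}
In a radial Loewner chain, let $2u_t$ be the length of an arc that moves with the flow and does not contain the tip in its interior. Then $\sin(u_t/2)\le e^{-t/2}$. In particular, $\sin u_t\le2e^{-t/2}$.
\end{lemma}

\begin{proof}
Let $2\beta$ be the counterclockwise distance from the tip to the arc. By \eqref{eq:sde},
\[
\partial_tu=-\frac{\sin u}{2\sin\beta\sin(\beta+u)}\le-\frac{\sin u}{1+\cos u}=-\tan(u/2).
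\]
Hence $\partial_t\log\sin(u/2)\le-1/2$.
\end{proof}

\begin{lemma}\label{lem:jensen}
Let $F>0$ be absolutely continuous on $[0,1]$ with $F'\le-cF/w$, where $w>0$. For every $p>0$, we have $F(1)\le(p/c)^p\int_0^1Fw^p$.
\end{lemma}

\begin{proof}
We have $(F^{-1/p})'\ge\frac cp(Fw^p)^{-1/p}$. Integrate, and apply Jensen's inequality to the convex function $s\mapsto s^{-1/p}$.
\end{proof}

\begin{lemma}\label{lem:tight}
Let $x\ge0$ and run $\bQ^x$ from a configuration with $u\le\pi/4$ and $w>0$. Then the family $(1/w_t)_{t\ge0}$ is tight, and $\inf_tH_t/H_0>0$ almost surely.
\end{lemma}

\begin{proof}
Put $\beta_i:=(V_i-W)/2$, so that $0<\beta_1<\beta_2<\pi$ and $\beta_2-\beta_1\le\pi/4$. By \eqref{eq:sde},
\[
d\beta_1=\Big(\frac12\cot\beta_1+\frac x4(\cot\beta_1+\cot\beta_2)\Big)dt-\frac{\sqrt\kappa}2\,dB.
\]
For small $\beta_1$, the drift of $\beta_1^{-1/4}$ is at most
\[
\tfrac14\beta_1^{-9/4}\big(\tfrac5{12}-\tfrac12\beta_1\cot\beta_1\big)\le-c\beta_1^{-9/4}.
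\]
Otherwise it is at most $C/(\pi-\beta_2)$. The same holds with $\beta_1$ and $\pi-\beta_2$ exchanged. So $U:=\beta_1^{-1/4}+(\pi-\beta_2)^{-1/4}$ has drift at most $C-U$.

It follows that $\sup_t\bQ^x[U_t]<\infty$, which gives tightness because $1/w\le CU^8$. The maximal inequality gives $\bQ^x(\sup_{t\le n}U_t>n^3)=O(n^{-2})$. By the Borel--Cantelli lemma, $1/w_t$ grows at most polynomially. By Lemma \ref{lem:arc}, the right side of the second equation in \eqref{eq:uH} is then integrable.
\end{proof}

\end{document}
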